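\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RS}{\widehat{\mathbb{C}}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Hq}{\mathbf{H}}
\newcommand{\Crit}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{A priori bounds for all Herman rings of bounded type}
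\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every invariant Herman ring of bounded type of a rational map is bounded by quasicircles whose dilatation depends only on the degree and on the bound of the rotation number. Nothing is assumed about the modulus or the critical orbits. Lim obtained such bounds for rings of the simplest configuration. The same estimate holds for every invariant quasicircle carrying a bounded type rotation. It follows that degenerating Herman rings of bounded type converge to a rotation quasicircle which lies in the Julia set and is not a boundary component of a rotation domain. We also show that, for periodic curves, the bound must depend on the period. The main tool is a conservation law for the Liouville measures of the two sides of an invariant curve.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
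\tableofcontents

\section{Introduction}

\subsection{On Herman rings}

A rotation domain of a rational map is either a Siegel disk or a Herman ring. Its boundary is best understood when the rotation number $\theta=[0;a_1,a_2,\ldots]$ is of \emph{bounded type}, that is, when
\[
\beta(\theta):=\sup_i a_i<\infty .
\]
Bounded type Siegel disks are quasidisks. This was shown for quadratic polynomials by Douady \cite{D87}, using the work of Herman and \'Swi\k{a}tek \cite{H86,S98}. It was extended to cubic polynomials by Zakeri \cite{Z99}, to all polynomials by Shishikura, and to all rational maps by Zhang \cite{Z11}, whose bound on the dilatation involves only the degree and the rotation number. Shishikura's surgery \cite{S87} carries Zhang's theorem over to Herman rings, but the resulting bound deteriorates as the modulus tends to zero.

Lim \cite[Theorem A]{Lim} removed the dependence on the modulus for rings of the \emph{simplest configuration}. There the map has degree $d_0+d_\infty-1$, the ring separates two superattracting fixed points of local degrees $d_0$ and $d_\infty$, and all other critical points lie on the boundary of the ring. His proof uses the near-degenerate regime of Kahn, Lyubich and Dudko \cite{K06,KL09,DL22}. To our knowledge, this is the strongest earlier result for non-symmetric rings. The pseudo-Siegel bounds of \cite{DL22} and of Dudko, Luo and Zhang \cite{DLZ26} go in a different direction: they allow unbounded type, but concern polynomials with all finite critical points on the boundary of a Siegel disk.

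Our main theorem has no hypothesis on the configuration.

\begin{thmx}[\emph{A priori bounds}]\label{thm:A}
Let $\He$ be an invariant Herman ring of a degree $d$ rational map $f$, with rotation number $\theta$ of bounded type. There is a $K$-quasiconformal map $\Psi:\RS\to\RS$, with $K$ depending only on $d$ and $\beta(\theta)$, which maps a round annulus $\{1<|z|<R\}$ conformally onto $\He$ and satisfies $f(\Psi(z))=\Psi(e^{2\pi i\theta}z)$ for $1\le |z|\le R$. In particular, both components of $\partial\He$ are $K$-quasicircles.
\end{thmx}

We deduce it from a statement about a single curve. Write $\T=\R/\mathbb Z$, which we also regard as the unit circle.

\begin{definition}
A Jordan curve $\Hq\subset\RS$ is a \emph{rotation curve} of $f$ with irrational rotation number $\theta$ if there is a homeomorphism $h:\T\to\Hq$ such that $f(h(x))=h(x+\theta)$. If $\Hq$ is also a quasicircle, it is a \emph{rotation quasicircle}.
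\end{definition}

\begin{thmx}[Rotation quasicircles]\label{thm:B}
Let $\Hq$ be a rotation quasicircle of a rational map of degree $d\geq2$, with rotation number $\theta$ of bounded type. Then $h$ extends to a $K$-quasiconformal map of $\RS$, with $K$ depending only on $d$ and $\beta(\theta)$.
\end{thmx}

The initial dilatation of $\Hq$ does not enter the bound, and $\Hq$ may contain critical points. Theorem \ref{thm:B} contains Lim's bound for Herman quasicircles of the simplest configuration \cite[\S8]{Lim}. Applied to the invariant curves in a Siegel disk, it also gives a proof of Zhang's bound that uses no surgery. We do not know whether a bounded type rotation curve must be a quasicircle in the first place.

\subsection{On Herman curves}

Lim conjectured in \cite[\S1.2]{Lim} that a limit of degenerating Herman rings of bounded type is always a Herman curve, and he proved this for the simplest configuration. Theorem \ref{thm:A} gives the following.

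\begin{corx}[Degeneration]\label{cor:C}
Let $f_n\to f$ in the space of rational maps of degree $d$. Suppose $f_n$ has an invariant Herman ring $\He_n$ with rotation number $\theta_n$, where $\sup_n\beta(\theta_n)<\infty$. Along a subsequence, $\theta_n$ tends to a bounded type number $\theta$, $\modu(\He_n)$ tends to some $\mu<\infty$, and $\overline{\He_n}$ tends to a compact set $\Hq$ in the Hausdorff topology. Moreover:
\begin{enumerate}
\item if $\mu>0$, then $\Hq$ is the closure of a Herman ring of $f$ of modulus $\mu$ and rotation number $\theta$;
\item if $\mu=0$, then $\Hq$ is a rotation quasicircle of $f$ with rotation number $\theta$. It contains a critical point, lies in the Julia set, and is not a boundary component of any rotation domain.
\end{enumerate}
\end{corx}

This proves the conjecture when a Herman curve is understood as a rotation curve in the Julia set that is not a boundary component of a rotation domain; compare Yang \cite{Y22}. The definition in \cite{Lim} asks formally for more, namely that $\Hq$ is not contained in the closure of a rotation domain. By (2), this holds for every rotation domain bounded by Jordan curves, and so for every one of bounded type. We do not exclude that $\Hq$ lies in the boundary of a rotation domain which is not bounded by Jordan curves. Such domains are conjectured not to exist.

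\subsection{On the period}

For rings and curves of period $p$, Theorems \ref{thm:A} and \ref{thm:B} apply to $f^p$ and give a bound in terms of $d$, $p$ and $\beta(\theta)$. One might hope to drop $p$, since a cycle of any length has at most $2d-2$ critical points available. For Theorem \ref{thm:B} this is impossible.

\begin{thmx}[Dependence on the period]\label{thm:D}
For every $\theta$ of bounded type and every $K\geq1$, some rational map of degree $6$ has a periodic Siegel disk of rotation number $\theta$ whose boundary is not a $K$-quasicircle.
\end{thmx}

\subsection{Outline}

Each side of $\Hq$ carries a Liouville measure on pairs of points of $\Hq$. Large mass between two well separated arcs means that the curve is nearly pinched. In \S\ref{sec:gain} we write the change of this measure under $f$ as a \emph{gain} $N$ minus a \emph{loss} $M$. The two have equal marginals, the loss is concentrated near the critical points, and the gain is positive semidefinite. Since a rotation preserves distances, gain and loss have equal mass on each combinatorial scale.

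In \S\S\ref{sec:spreading}--\ref{sec:trading} we show that degeneration on some scale forces a comparable gain on nearby scales. In \S\ref{sec:bounding} we show that the total gain over a long range of scales is controlled by the degeneration at the two ends of the range alone. Indeed, planarity and positivity force a definite part of the gain to sit very close to the diagonal, and the conservation law bounds that part. These estimates are compatible only if the degeneration is bounded (\S\ref{sec:bounds}). Corollary \ref{cor:C} and Theorem \ref{thm:D} are proved in \S\ref{sec:limits} and \S\ref{sec:period}.

The plan of spreading degeneration around the curve and playing it against a loss under pullback comes from \cite{K06,DL22,Lim}, and \S\ref{sec:spreading} is an analogue of \'Swi\k{a}tek's cross-ratio inequality. We do not use the Covering Lemma or the Quasi-Additivity Law. The measures $N$ and $M$ can be read as measures of Brownian excursions, in the spirit of conformal restriction \cite{LSW03}, although our proofs use only Green's functions. The passage from invariant curves to the boundary follows Shishikura and Zhang \cite{Z11}.

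\section{Preliminaries}\label{sec:prelim}

\subsection{Setup and notation}

Until the end of the proof of Theorem \ref{thm:B}, we fix $f$, $\Hq$, $\theta$ and $h$ as in that theorem. We identify $\Hq$ with $\T$ through $h$, so that $f(x)=x+\theta$ on $\Hq$. Lengths $|I|$ and distances $|x-y|$ are those of $\T$, and $aI$ is the arc with the same midpoint as $I$ and length $a|I|$. The letter $C$ and the symbol $O(\cdot)$ denote bounds that depend only on $d$ and $\beta(\theta)$; the value of $C$ may change from line to line. We use the following notation:
\begin{itemize}
\item[$\rhd$] $Y^+$ and $Y^-$ are the components of $\RS\setminus\Hq$;
\item[$\rhd$] $\Crit$ is the finite, possibly empty, set of critical points on $\Hq$;
\item[$\rhd$] $\ell_n:=2^{-n}$ and $D_n:=\{(x,y)\in\T^2:|x-y|\le\ell_n\}$ for $n\geq0$;
\item[$\rhd$] $\Delta_n:=D_n\setminus D_{n+1}$, so that $\Delta_0=\emptyset$;
\item[$\rhd$] $\mathcal R(x,y):=(x+\theta,y+\theta)$.
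\end{itemize}

For a critical value $v$ of $f$, let $\omega_v$ be the harmonic measure on $\Hq$ seen from $v$ if $v\notin\Hq$, and the unit mass at $v$ if $v\in\Hq$. Define a measure $\nu$ on $\Hq$ by
\[
\nu(T):=\sum_v\omega_v(f(T)).
\]
Its total mass is at most $2d-2$, and each point of $\Crit$ has mass at least $1$. This measure is all we need to know about the position of the critical points.

\subsection{Irrational rotations}

The bounded type assumption enters through the following standard fact about continued fractions.

\begin{lemma}\label{lem:rotation}
There is $Q=Q(\beta(\theta))$ such that, for $0<\ell<1/8$, the set $\{k\theta:0\le k\le Q/\ell\}$ meets every arc of length $\ell$ and has $O(1)$ points in every arc of length $8\ell$.
\end{lemma}

\subsection{Encoding degeneration}

A Riemann map $\varphi^\pm:Y^\pm\to\D$ extends to a homeomorphism of the closures. The \emph{Liouville measure} $L^\pm$ on $\T^2$ (cf. \cite{B88}) is the pullback under $\varphi^\pm\times\varphi^\pm$ of $|dz||dw|/|z-w|^2$. It is symmetric, finite on each $\T^2\setminus D_n$, and vanishes on the diagonal and on the sets $\{x\}\times\T$. The mass of a box is the logarithm of a cross-ratio. For cyclically ordered $a,b,c,e\in\T$, Ptolemy's identity gives
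\[
\exp\big(-L^\pm([a,b]\times[c,e])\big)+\exp\big(-L^\pm([b,c]\times[e,a])\big)=1 .
\]
Hence, if arcs $I,I',J,J'$ have disjoint interiors and occur in this cyclic order, then
\begin{equation}\label{eq:crossing}
\min\{L^\pm(I\times J),\,L^\pm(I'\times J')\}\le\log2 .
\end{equation}

Put $L:=L^++L^-$. We measure the degeneration on level $n$ by the \emph{width}
\[
W_n:=\sup_{|I|=\ell_n}L\big((I\times\T)\setminus D_n\big).
\]
Note that $W_0=0$.

\begin{lemma}\label{lem:criterion}
If $W_n\le\mathbf W$ for all $n\geq3$, then $h$ extends to a quasiconformal map of $\RS$ with dilatation depending only on $\mathbf W$.
\end{lemma}

\begin{proof}
Let $I\times J$ be a box of mass $\log2$ for the Liouville measure of the round circle, with $|I|\le|J|$. Then $\dist(I,J)>|I|/4$, because otherwise this mass would be at least $\log(25/9)$. Choose $n\geq3$ with $|I|/8<\ell_n\le|I|/4$, and cover $I$ by eight subarcs of length $\ell_n$. This gives $L(I\times J)\le8\mathbf W$.

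Write $\varphi^\pm\circ h$ in M\"obius coordinates as an increasing homeomorphism $H$ of $\R$. The boxes $[x-t,x]\times[x+t,\infty]$ and $[x,x+t]\times[-\infty,x-t]$ have round mass $\log2$. Their $L^\pm$-masses are $\log(1+\rho)$ and $\log(1+\rho^{-1})$, where
\[
\rho=\frac{H(x)-H(x-t)}{H(x+t)-H(x)}.
\]
So $H$ is $e^{8\mathbf W}$-quasisymmetric. By the Beurling--Ahlfors theorem \cite{BA56}, $h$ extends quasiconformally to each side of the circle with controlled dilatation. The two extensions glue to a quasiconformal map of $\RS$.
\end{proof}

For a continuous function $u:\Hq\to\R$, let $\tilde u$ be its harmonic extension to both sides. Douglas's formula \cite{D31} reads
\[
E^\pm(u):=\frac12\iint(u(x)-u(y))^2\,dL^\pm=\pi\int_{Y^\pm}|\nabla\tilde u|^2 .
\]
We call $E:=E^++E^-$ the \emph{energy}.

\begin{lemma}\label{lem:degree}
We have $E(u\circ f)\le d\,E(u)$.
\end{lemma}

\begin{proof}
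Assume $E(u)<\infty$. A quasicircle has zero area and is removable for continuous $W^{1,2}$ functions, as one sees by straightening it to a round circle. Thus $\tilde u\in W^{1,2}(\RS)$. The function $\tilde u\circ f$ is a continuous $W^{1,2}$ extension of $u\circ f$, and its Dirichlet integral is $d$ times that of $\tilde u$. Now apply the Dirichlet principle on each side.
\end{proof}

\section{Gain and loss of Liouville measure}\label{sec:gain}

\begin{proposition}\label{prop:NM}
There are symmetric positive measures $N^\pm$ and $M^\pm$ on $\T^2$ with the following properties.
\begin{enumerate}
\item $N^\pm\le L^\pm$, and $L^\pm(X)+M^\pm(X)=L^\pm(\mathcal RX)+N^\pm(X)$ for every Borel set $X\subset\T^2$.
\item $N^\pm(A\times\T)=M^\pm(A\times\T)$ for every Borel set $A\subset\T$. This number is finite if $\overline A\cap\Crit=\emptyset$.
\item $\iint u(x)u(y)\,dN^\pm\geq0$ for every bounded real Borel function $u$ with compact support in $\T\setminus\Crit$.
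\item If $T$ is an open arc with $|T|\le1/2$ and $\nu(T)\le1/4$, then $M^\pm(T\times T)\le2\pi\nu(T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a side and omit the sign. We work in the coordinate $\varphi$, and set
\[
U:=\varphi(Y\cap f^{-1}(Y)),\qquad g:=\varphi\circ f\circ\varphi^{-1}:U\to\D,\qquad S:=\partial\D\setminus\varphi(\Crit).
\]
Near a point of $\Hq\setminus\Crit$, the map $f$ is a homeomorphism that preserves $\Hq$ and its orientation, so it preserves the two sides. Hence each $z_0\in S$ has a half-neighborhood $O=\D\cap\{|z-z_0|<r\}$ contained in $U$. By reflection, $g$ extends conformally across $S$. On $\partial\D$ it is the homeomorphism corresponding to $x\mapsto x+\theta$.

We will use the boundary Harnack inequality. If $z_1\in O$ is fixed, and $\chi\geq0$ is harmonic in $O$ and vanishes on $\partial O\cap\partial\D$, then
\begin{equation}\label{eq:harnack}
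\chi(z)\le c\,(1-|z|)\,\chi(z_1)\qquad\text{for $z\in O$ near $z_0$},
\end{equation}
where $c$ and the neighborhood do not depend on $\chi$.

Let $G(z,w)=\log|(1-\bar zw)/(z-w)|$. Let $G_U$ be the Green's function of $U$, taken to be zero for points in different components. On $U\times U$ define
\[
\Gamma_N(z,w):=G(z,w)-G_U(z,w),\qquad \Gamma_M(z,w):=G(g(z),g(w))-G_U(z,w).
\]
Both are symmetric, and both are nonnegative by the maximum principle. Near $S\times S$ the logarithmic poles cancel, because $g$ is injective on $S$ and conformal near it. There, both functions are harmonic in each variable, vanish when either variable reaches $S$, and are locally bounded by \eqref{eq:harnack}. By reflection they extend real-analytically to a neighborhood of $S\times S$. Let $\partial_1$ and $\partial_2$ be the inward normal derivatives in the two variables, and define
\[
dN:=\tfrac12\,\partial_1\partial_2\Gamma_N\,|dz||dw|,\qquad dM:=\tfrac12\,\partial_1\partial_2\Gamma_M\,|dz||dw|
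\]
on $S\times S$. The densities are continuous, symmetric and nonnegative. We give the complement of $S\times S$ no mass.

(1) Off the diagonal, $\frac12\partial_1\partial_2G=|z-w|^{-2}$. So the claims follow by differentiating $\Gamma_N\le G$ and $G(z,w)+\Gamma_M(z,w)=G(g(z),g(w))+\Gamma_N(z,w)$.

(2) The function $\partial_2G$ is $2\pi$ times the Poisson kernel, and $g$ is a diffeomorphism from $S$ onto the complement of a finite set. So for $z\in U$, the normal derivatives in $w$ of $G(z,w)$ and of $G(g(z),g(w))$ both have integral $2\pi$ over $S$. Therefore
\[
\int_S\partial_2\Gamma_N(z,w)\,|dw|=\int_S\partial_2\Gamma_M(z,w)\,|dw|\le2\pi .
\]
As functions of $z$, the integrands are nonnegative, harmonic in $U$, and zero on $S$. By \eqref{eq:harnack} and dominated convergence, we may take the normal derivative at $z\in S$ under the integral sign, and the result is locally bounded on $S$. This proves (2).

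(3) For a smooth signed measure $\sigma$ with compact support in $U$,
\[
\iint G_U\,d\sigma\,d\sigma=\sup_{\xi\in C_c^\infty(U)}\Big(2\int\xi\,d\sigma-\frac1{2\pi}\int|\nabla\xi|^2\Big).
\]
The right side can only increase when $U$ is replaced by $\D$. So the continuous kernel $\Gamma_N$ is positive semidefinite. The same is then true of $\Gamma_N(rz,rw)/(1-r)^2$ on compact subsets of $S$, and of its limit $\partial_1\partial_2\Gamma_N$ as $r\to1$.

(4) Since $\nu(T)<1$, the arc $f(T)$ contains no critical value. Map $Y$ conformally onto the strip $\Sigma=\{0<\im\zeta<1\}$ so that $f(T)$ corresponds to $\R$. The harmonic measure of $f(T)$ becomes $1-\im\zeta$. A critical value $v\in Y$ becomes a point $s_v+i(1-\delta_v)$ with $s_v\in\R$, where
\[
\delta_v=\omega_v(f(T)),\qquad \sum_{v\in Y}\delta_v\le\nu(T)\le\tfrac14 .
\]
Remove from $\Sigma$ the vertical slits joining these points to the upper side. The remaining domain $\Omega$ is simply connected and free of critical values. So the inverse of $f:T\to f(T)$ continues to an inverse branch of $f$ on $\Omega$. Its image is connected, avoids $\Hq$ and meets $Y$. In our coordinates it is therefore a map $\psi:\Omega\to U$.

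Consider the harmonic function
\[
\eta(z):=\frac1{2\pi}\int_T\partial_2\Gamma_M(z,w)\,|dw|,\qquad z\in U .
\]
As in (2), $\eta$ vanishes on $S$, and $M(T\times T)$ is $\pi$ times the integral over $T$ of its inward normal derivative. Since $G_U\geq0$, we have $0\le\eta(\psi(\zeta))\le1-\im\zeta$. So $\eta\circ\psi$ is a bounded harmonic function on $\Omega$ that vanishes on both sides of the strip and is at most $\delta_v$ along the slit of $v$.

Let $\chi_v$ be the harmonic measure in $\Sigma$ of the segment $i+[s_v-\delta_v,s_v+\delta_v]$. It differs from the harmonic measure of this segment in the half-plane $\{\im\zeta<1\}$ by at most $1-\im\zeta$. So $\chi_v\geq\frac12-\frac14$ on the slit of $v$. By the maximum principle,
\[
\eta\circ\psi\le4\sum_v\delta_v\chi_v .
\]
We have $\int_\R\chi_v(s+it)\,ds=2\delta_vt$, so the normal derivative of $\chi_v$ has integral $2\delta_v$ over $\R$. Such integrals are conformally invariant. Hence $M(T\times T)\le8\pi\sum_v\delta_v^2\le2\pi\nu(T)$.
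\end{proof}

From now on, $N:=N^++N^-$ and $M:=M^++M^-$. The set $\T^2\setminus D_n$ is invariant under $\mathcal R$ and has finite $L$-mass. So (1) yields the \emph{conservation law}
\begin{equation}\label{eq:conservation}
M(\T^2\setminus D_n)=N(\T^2\setminus D_n)<\infty .
\end{equation}
We call $N_j:=N(\Delta_j)$ the \emph{gain on level $j$}.

\section{Spreading degeneration}\label{sec:spreading}

Away from the critical points, Lemma \ref{lem:degree} can be replaced by an additive estimate.

\begin{lemma}\label{lem:additive}
Let $u:\T\to[0,1]$ be continuous. Suppose $u\circ f$ has compact support in an open arc $T$ with $|T|\le1/2$ and $\nu(T)\le1/4$. Then $E(u\circ f)\le E(u)+4\pi\nu(T)$.
\end{lemma}

\begin{proof}
Put $w=u\circ f$, and integrate $\frac12(w(x)-w(y))^2$ against the identity in Proposition \ref{prop:NM}(1). Expand the square in the integrals against $M$ and $N$. By Proposition \ref{prop:NM}(2), the terms containing $w^2$ are finite and cancel. What remains is
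\[
E(w)=E(u)+\iint w(x)w(y)\,dM-\iint w(x)w(y)\,dN\le E(u)+M(T\times T).
\]
Now use Proposition \ref{prop:NM}(4) on both sides of $\Hq$.
\end{proof}

Consequently, one test function of small energy controls a whole level.

\begin{proposition}\label{prop:spreading}
Let $n\geq3$ and let $J$ be a closed arc of length $\ell_{n+1}$. Let $u:\T\to[0,1]$ be continuous, equal to $1$ on $J$, and equal to $0$ outside $3J$. Then
\[
W_n\le C\,(1+E(u)).
\]
\end{proposition}

\begin{proof}
Let $T$ be the interior of $4J$. For $0\le k\le Q/\ell_{n+2}$, the function $u_k:=u\circ f^k$ has compact support in $T_k:=T-k\theta$. By Lemma \ref{lem:rotation}, each point lies in $O(1)$ of these arcs. So $s:=\sum_k\nu(T_k)=O(1)$, and at most $4s$ indices have $\nu(T_k)>1/4$. To pass from $u_{k-1}$ to $u_k$, use Lemma \ref{lem:degree} at those indices and Lemma \ref{lem:additive} at all others. This gives
\[
E(u_k)\le d^{4s}\,(E(u)+4\pi s)\qquad\text{for all }k\le Q/\ell_{n+2}.
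\]

By Lemma \ref{lem:rotation} again, any arc $I$ of length $\ell_{n+2}$ lies in $J-k\theta$ for one of these $k$. If $x\in I$ and $|x-y|>\ell_n=2|J|$, then $u_k(x)=1$ and $u_k(y)=0$. Hence $L((I\times\T)\setminus D_n)\le E(u_k)$. An arc of length $\ell_n$ is a union of four such arcs.
\end{proof}

We apply this to two choices of $u$. In view of Lemma \ref{lem:criterion}, the first one recovers, for rational maps, Petersen's theorem \cite{P04} that $h$ is quasisymmetric.

\begin{corollary}\label{cor:finite}
The number $\mathbf W:=\sup_{n\geq3}W_n$ is finite.
\end{corollary}

\begin{proof}
Let $\Phi:\RS\to\RS$ be a quasiconformal map sending $\Hq$ to the unit circle. Among the closed arcs of length $\ell_{n+1}$, choose $J$ so that the spherical length $s$ of $\Phi(J)$ is minimal. The function $\xi(z)=\max\{0,1-\dist(z,\Phi(J))/s\}$, defined with the spherical distance, has Dirichlet integral bounded by an absolute constant. By minimality, $u=\xi\circ\Phi|_{\Hq}$ vanishes outside $3J$. Its energy is bounded in terms of the dilatation of $\Phi$, independently of $n$. Apply Proposition \ref{prop:spreading}.
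\end{proof}

\begin{corollary}\label{cor:average}
For $n\geq3$, we have $W_n\le C\big(1+\sum_{j\geq1}2^{-|j-n|}\,\ell_j\,L(\Delta_j)\big)$.
\end{corollary}

\begin{proof}
Take $u$ as in Proposition \ref{prop:spreading}, affine on each component of $3J\setminus J$, and put $u^t(x)=u(x+t)$. For $(x,y)\in\Delta_j$,
\[
\int_\T(u^t(x)-u^t(y))^2\,dt\le C\ell_n\min\{1,\ell_j^2/\ell_n^2\}=C\,2^{-|j-n|}\ell_j .
\]
By Fubini's theorem, some $t$ has $E(u^t)\le C\sum_j2^{-|j-n|}\ell_jL(\Delta_j)$. Apply Proposition \ref{prop:spreading} to this $u^t$.
\end{proof}

\section{Trading degeneration for gain}\label{sec:trading}

A box can be rotated until it crosses itself. If it is heavy, its mass must therefore have been gained along the way.

\begin{lemma}\label{lem:trading}
For $j\geq1$, we have $\ell_j\,L(\Delta_j)\le C\,(1+N_{j-1}+N_j+N_{j+1})$.
\end{lemma}

\begin{proof}
Cut $\T$ into arcs of length $\ell:=\ell_{j+3}$. The set $\Delta_j$ is covered by $O(1/\ell_j)$ boxes $X=I\times J$ that are formed from these arcs and meet $\Delta_j$. Each such box lies in the $\mathcal R$-invariant set $\Delta^*:=D_{j-1}\setminus D_{j+2}$. In particular, both gaps between $I$ and $J$ have length at least $2\ell$.

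Choose $k\le Q/\ell$ with $k\theta\in[\ell,2\ell]$ modulo $1$. Then $I$, $I+k\theta$, $J$, $J+k\theta$ are cyclically ordered and have disjoint interiors. By \eqref{eq:crossing}, either $L^\pm(X)$ or $L^\pm(\mathcal R^kX)$ is at most $\log2$. Proposition \ref{prop:NM}(1) gives
\[
L^\pm(X)\le L^\pm(\mathcal R^kX)+\sum_{i=0}^{k-1}N^\pm(\mathcal R^iX).
\]
By Lemma \ref{lem:rotation}, each point lies in $O(1)$ of the boxes $\mathcal R^iX$. In either case, therefore, $L^\pm(X)\le\log2+C\,N^\pm(\Delta^*)$. Sum over the boxes and the two sides.
\end{proof}

Together with Corollary \ref{cor:average}, this proves the first of our two main estimates.

\begin{proposition}\label{prop:first}
For $n\geq3$,
\[
W_n\le C\Big(1+\sum_{j\geq0}2^{-|j-n|}N_j\Big).
\]
\end{proposition}

\section{Bounding the gain}\label{sec:bounding}

The second main estimate goes in the opposite direction. Its essential feature is that the coefficient of $W_p+W_q$ does not grow with $q-p$.

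\begin{proposition}\label{prop:second}
For $0\le p<q$ with $q\geq3$,
\[
\sum_{j=p}^{q-1}N_j\le C\,\big(W_p+W_q+4^{q-p}\big).
\]
\end{proposition}

For $n\geq3$, partition $\T$ into $2^n$ half-open arcs of length $\ell_n$, which we call the \emph{tiles} of level $n$. For a tile $I$, let $T_I$ be the interior of $4I$. We call $I$ \emph{critical} if $\nu(T_I)>1/4$. Each point lies in at most four arcs $T_I$, so $\sum_I\nu(T_I)\le8d$ and there are at most $32d$ critical tiles. Let $A_n$ be their union. Then
\begin{equation}\label{eq:critical}
N\big((A_n\times\T)\setminus D_n\big)\le L\big((A_n\times\T)\setminus D_n\big)\le32d\,W_n .
\end{equation}
The closure of a non-critical tile is disjoint from $\Crit$. For $n\le2$, we set $A_n:=\T$.

\subsection{Gain near the diagonal}

The conservation law bounds the gain on all deep levels at once, away from the critical tiles.

\begin{lemma}\label{lem:flux}
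Let $P_n:=(\T\setminus A_n)\times\T$. Then $N(P_n\cap D_n)\le C\,(1+W_n)$.
\end{lemma}

\begin{proof}
For $n\le2$ the set $P_n$ is empty, so let $n\geq3$. The set $P_n\cap D_n$ is covered by the squares $T_I\times T_I$ of the non-critical tiles. So $M(P_n\cap D_n)\le C$ by Proposition \ref{prop:NM}(4). By Proposition \ref{prop:NM}(2) and \eqref{eq:conservation},
\[
N(P_n)=M(P_n)\le C+M(\T^2\setminus D_n)=C+N(\T^2\setminus D_n).
\]
Subtracting the finite number $N(P_n\setminus D_n)$ from both ends, we get
\[
N(P_n\cap D_n)\le C+N\big((A_n\times\T)\setminus D_n\big).
\]
The lemma now follows from \eqref{eq:critical}.
\end{proof}

\subsection{Planarity}

Up to an additive error, at least a third of the gain lies near the diagonal. The argument is the one behind Hoffman's bound for the chromatic number of a graph \cite{H70}.

\begin{lemma}\label{lem:planar}
Let $X$ be the union of distinct non-critical tiles $I_1,\ldots,I_r$ of the same level. Then
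\[
N(X\times X)\le3\sum_{i=1}^rN(I_i\times I_i)+5r^2 .
\]
\end{lemma}

\begin{proof}
Fix a side. Join $I_i$ and $I_j$, $i\neq j$, by a chord whenever $L^\pm(I_i\times I_j)>\log2$. By \eqref{eq:crossing}, no two chords cross. The graph is thus outerplanar, so it has a proper coloring with three colors. Let $X_1,X_2,X_3$ be the unions of the tiles of each color. By Proposition \ref{prop:NM}(3) and the Cauchy--Schwarz inequality,
\[
N^\pm(X\times X)\le3\sum_{c=1}^3N^\pm(X_c\times X_c).
\]
For distinct tiles of the same color, $N^\pm(I_i\times I_j)\le L^\pm(I_i\times I_j)\le\log2$. So the right side is at most $3\sum_iN^\pm(I_i\times I_i)+3r^2\log2$. Add the estimates for the two sides.
\end{proof}

\subsection{Proof of Proposition \ref{prop:second}}

The sum to be estimated equals $N(D_p\setminus D_q)$. Let $X$ be the union of the non-critical tiles $I_1,\ldots,I_r$ of level $q$ that come within distance $\ell_p$ of $A_p$. Then $r=O(2^{q-p})$. Every pair $(x,y)\in D_p\setminus D_q$ is of at least one of three kinds.
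\begin{enumerate}
\item $x\notin A_p$. By Lemma \ref{lem:flux}, these pairs have $N$-mass at most $C(1+W_p)$.
\item $x\in A_q$ or $y\in A_q$. By \eqref{eq:critical} and symmetry, these pairs have $N$-mass at most $CW_q$.
\item $(x,y)\in X\times X$. The squares $I_i\times I_i$ are disjoint subsets of $P_q\cap D_q$. So by Lemmas \ref{lem:flux} and \ref{lem:planar}, these pairs have $N$-mass at most $C(W_q+4^{q-p})$.
\end{enumerate}
Adding the three bounds proves the proposition. \qed

\section{A priori bounds}\label{sec:bounds}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Corollary \ref{cor:finite}, $\mathbf W=\sup_{n\geq3}W_n$ is finite. By Lemma \ref{lem:criterion}, it suffices to show that $\mathbf W=O(1)$. Proposition \ref{prop:second}, with $(p,q)=(0,3)$ and with $(p,q)=(j,j+1)$ for $j\geq3$, gives
\begin{equation}\label{eq:single}
N_j\le C\,(1+\mathbf W)\qquad\text{for all }j\geq0 .
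\end{equation}
Let $m\geq1$ be an integer to be chosen at the end. The constants $C$ below do not depend on $m$.

First we find levels of relatively small width. Let $B$ be a block of $m$ consecutive integers, all at least $3$. The weight $\sum_{n\in B}2^{-|j-n|}$ is at most $3$ for each $j\in B$, and its sum over all $j\notin B$ is at most $4$. Summing Proposition \ref{prop:first} over $n\in B$, and using \eqref{eq:single} and Proposition \ref{prop:second}, we obtain
\[
\sum_{n\in B}W_n\le C\Big(m+\mathbf W+\sum_{j\in B}N_j\Big)\le C\,(\mathbf W+4^m).
\]
So every such block contains a level whose width is at most
\[
w:=C\,(\mathbf W/m+4^m).
\]

Next we use these levels as the ends of a range. Given $n\geq3$, choose $q\in(n+m,n+2m]$ with $W_q\le w$. If $n-2m\geq3$, choose $p\in[n-2m,n-m)$ with $W_p\le w$. Otherwise take $p=0$, so that $W_p=0$. In both cases $q-p\le4m+2$, and Proposition \ref{prop:second} gives
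\[
\sum_{|j-n|\le m}N_j\le C\,(w+4^{4m}).
\]
Insert this in Proposition \ref{prop:first}, and use \eqref{eq:single} for $|j-n|>m$. We get
\[
W_n\le C\big(w+4^{4m}+2^{-m}(1+\mathbf W)\big)\le C_0\,\big(\mathbf W/m+4^{4m}\big),
\]
where $C_0$ depends only on $d$ and $\beta(\theta)$. Take $m=\lceil2C_0\rceil$ and the supremum over $n$. Since $\mathbf W$ is finite, it follows that $\mathbf W\le2C_0\,4^{4m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\phi:\{1<|z|<R\}\to\He$ be a conformal linearization. The image of each circle $\{|z|=r\}$, $1<r<R$, is an analytic rotation curve. By Theorem \ref{thm:B}, the restriction of $\phi$ to this circle extends to a $K$-quasiconformal map $\Phi_r$ of $\RS$, with $K=K(d,\beta(\theta))$. For $1<r<r'<R$, define
\[
\Psi_{r,r'}(z):=\begin{cases}\Phi_r(z),&|z|\le r,\\ \phi(z),&r\le|z|\le r',\\ \Phi_{r'}(z),&|z|\geq r'.\end{cases}
\]
All three maps preserve orientation, so $\Psi_{r,r'}$ is a homeomorphism of $\RS$, and it is $K$-quasiconformal. As $r\to1$ and $r'\to R$, these maps agree with $\phi$ on an exhaustion of the annulus. So a subsequence converges uniformly to a $K$-quasiconformal extension $\Psi$ of $\phi$. The conjugacy extends to the closed annulus by continuity.
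\end{proof}

\section{Degenerating Herman rings}\label{sec:limits}

In the last two sections we use the following known result. For rings, it follows from the case of disks by Shishikura's surgery; see \cite[\S2.1]{Lim}.

\begin{theorem}[\cite{Z11,S87}]\label{thm:critical}
Each boundary component of an invariant Siegel disk or Herman ring of bounded type of a rational map contains a critical point.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The irrational numbers with $\beta$ below a given bound form a compact set, so we may assume $\theta_n\to\theta$ with $\theta$ of bounded type. Let $\Psi_n$ and $R_n$ be given by Theorem \ref{thm:A}. The maps $\Psi_n$ are $K$-quasiconformal for a common $K$.

\emph{The two components of $\RS\setminus\overline{\He_n}$ have spherical diameter bounded below.} Suppose that one of them, $B_n$, shrinks along a subsequence. Since the $f_n$ are equicontinuous, the open set $f_n(B_n)$ shrinks too. Its boundary lies in $f_n(\partial B_n)=\partial B_n$, so $f_n(B_n)\subset\overline{B_n}$ for large $n$. Then $\overline{B_n}\cup\He_n$ is a forward invariant open set that omits a disk, and so it lies in the Fatou set. This is impossible, as $\partial B_n$ lies in the Julia set.

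It follows that the moduli are bounded, and we may assume $R_n\to R\in[1,\infty)$.

\emph{A subsequence of $\Psi_n$ converges uniformly to a $K$-quasiconformal map $\Psi$.} Otherwise, by the standard convergence theorem \cite[Chapter II, \S5]{LV73}, a subsequence converges to a constant locally uniformly off a single point. On the unit circle,
\[
\Psi_n(z)=f_n\big(\Psi_n(e^{-2\pi i\theta_n}z)\big),
\]
so the convergence is then uniform on the whole circle. Hence one of the two disks bounded by $\Psi_n(\partial\D)$ shrinks to a point. Each of them contains a component of $\RS\setminus\overline{\He_n}$, which is a contradiction.

Thus $\overline{\He_n}\to\Hq:=\Psi(\{1\le|z|\le R\})$, and $f(\Psi(z))=\Psi(e^{2\pi i\theta}z)$ for $1\le|z|\le R$. By Theorem \ref{thm:critical} and passage to the limit, each of the rotation curves $\Psi(\{|z|=1\})$ and $\Psi(\{|z|=R\})$ contains a critical point of $f$. Since orbits are dense in a rotation curve, such a curve lies either in the Julia set or in a rotation domain. So these two lie in the Julia set. If $R>1$, then $\Psi$ is conformal on the open annulus, and (1) follows.

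Let $R=1$. It remains to show that $\Hq$ is not a boundary component of a rotation domain $V$. Suppose it is. Passing to iterates, we may assume $f(V)=V$. Take an invariant analytic curve $\gamma\subset V$, and choose coordinates in which $\gamma$ separates $\Hq$ from $\infty$. The closed annulus $\mathcal A\subset\C$ between $\gamma$ and $\Hq$ is invariant under $f$.

Let $\gamma_n$ be the core curve of $\He_n$, and let $\mathcal A_n$ be the open annulus between $\gamma$ and $\gamma_n$. For large $n$, the closure of $\mathcal A_n$ lies in a small neighborhood of $\mathcal A$, so it contains no pole of $f_n$. Also, $f_n$ maps each of $\gamma$ and $\gamma_n$ onto a Jordan curve, injectively and preserving orientation. By the argument principle, $f_n$ is injective on $\mathcal A_n$. But $\mathcal A_n$ contains a boundary component of $\He_n$, and so it contains a critical point by Theorem \ref{thm:critical}. This contradiction proves (2).
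\end{proof}

\section{Periodic Siegel disks}\label{sec:period}

The idea is to produce unicritical polynomials of arbitrarily high degree as rescaling limits, in the sense of \cite{Ki15}, of maps of degree $6$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Fix $k\geq1$, and put $m=2^k$ and $\lambda=e^{2\pi i\theta}$. For small $\eps>0$, let $\rho=\eps^m$ and $\sigma=\rho^{9/10}$. For $a,b\in\C$, consider
\[
f_\eps(z)=\frac{z^6+\sigma^4\eps\,(a+bz/\rho)}{z^4+\sigma^4}.
\]
As $\eps\to0$, the following limits hold locally uniformly in $w\in\C^*$ and $(a,b)\in\C^2$:
\[
\tau^{-2}f_\eps(\tau w)\to w^2\quad\text{for }\tau=\eps^{2^i},\ 0\le i<k,\qquad\quad \eps^{-1}f_\eps(\rho w)\to a+bw .
\]
For the first, note that $\tau\geq\rho^{1/2}$, so that $\sigma/\tau$, $\sigma^4/\tau^6$ and $\sigma^4/(\rho\tau^5)$ tend to $0$. For the second, $\rho/\sigma$ and $\rho^6/(\sigma^4\eps)$ tend to $0$. Composing, we get
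\[
F_\eps(w):=\eps^{-1}f_\eps^{k+1}(\eps w)\to a+bw^m .
\]

The holomorphic map $(a,b)\mapsto(F_\eps(1),F_\eps'(1))$ converges to the linear isomorphism $(a,b)\mapsto(a+b,mb)$. So we can choose $(a,b)$, depending on $\eps$ and tending to $(1-\lambda/m,\lambda/m)$, such that $F_\eps(1)=1$ and $F_\eps'(1)=\lambda$. With this choice,
\[
F_\eps(w)\to P(w):=1+\lambda\,(w^m-1)/m\qquad\text{locally uniformly on }\C^* .
\]
For small $\eps$, the term containing $b$ dominates the numerator of $f_\eps$ on the circle $|z|=\sigma$, so $f_\eps$ has degree $6$. The point $\eps$ has period $k+1$ under $f_\eps$. By Siegel's theorem \cite{S42}, it is the center of a Siegel disk $\eps Z_\eps$, where $Z_\eps$ is the Siegel disk of $F_\eps$ at $1$.

Suppose $\partial Z_\eps$ is a $K$-quasicircle for all small $\eps$. Then the linearization $\phi_\eps:\D\to Z_\eps$, with $\phi_\eps(0)=1$, extends to a $K^2$-quasiconformal map of $\RS$. The $F_\eps$ are univalent on a fixed disk about $1$ and have the same multiplier, so Siegel's estimate shows that $Z_\eps$ contains a fixed disk about $1$. Also, $Z_\eps$ omits three repelling periodic points of $F_\eps$ that converge to distinct repelling periodic points of $P$. Hence a subsequence of $\phi_\eps$ converges uniformly to a $K^2$-quasiconformal map $\phi$. This map is conformal in $\D$ and satisfies $P(\phi(z))=\phi(\lambda z)$ there. So $Z:=\phi(\D)$ is a bounded domain on which $P$ is injective, and in particular $0\notin Z$.

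If $0\notin\overline Z$, then $F_\eps'$ has no zero near $\overline Z$ for small $\eps$, contrary to Theorem \ref{thm:critical}. Therefore $0\in\partial Z$. Precompose $\phi$ with a M\"obius automorphism of $\D$ so that it fixes $\infty$, and let $w_0$ be the image of the origin. A $K^2$-quasiconformal map of $\C$ distorts circles by a bounded factor. So $Z$ contains the disk $\{|w-w_0|<c|w_0|\}$, where $c=c(K)>0$. If $m>2\pi/c$, this disk contains both $w_0$ and $e^{2\pi i/m}w_0$, which have the same image under $P$. This is a contradiction.

Thus, once $2^k>2\pi/c(K)$, there are arbitrarily small $\eps$ for which $\partial Z_\eps$ is not a $K$-quasicircle.
\end{proof}

\end{document}
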